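\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Cor]{Example}
\newtheorem{Rem}[Cor]{Remark}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\secref#1{\S\ref{#1}}
\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cO{{\mathcal O}} \def\cL{{\mathcal L}} \def\cR{{\mathcal R}}
\def\fm{{\mathfrak m}} \def\fg{{\mathfrak g}} \def\fs{{\mathfrak s}}
\def\fl{{\mathfrak l}} \def\fc{{\mathfrak c}} \def\fsl{{\mathfrak{sl}}}
\def\e{\varepsilon}
\def\Diff{\operatorname{Diff}} \def\Lie{\operatorname{Lie}}
\def\End{\operatorname{End}} \def\Sym{\operatorname{Sym}}
\def\dv{\operatorname{div}} \def\id{\operatorname{id}}
\def\spec{\operatorname{Spec}} \def\sgn{\operatorname{sgn}}

\begin{document}

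\title{A Tits alternative for groups of local diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider groups of germs of holomorphic diffeomorphisms in even
  dimension, and of real analytic diffeomorphisms in any dimension
  greater than one. We prove that such a group is virtually solvable,
  contains a non-abelian free group, or preserves a formal geometric
  structure from a short list. In the complex plane the list reduces
  to an invariant curve or a finite group of symmetries.

  The proof has two parts. We extend Cartan's classification of
  infinite Lie algebras of vector fields to an isolated singular
  point, and we give a ping-pong argument that applies to germs
  tangent to the identity. The resulting free groups can be chosen
  with prescribed jets. In even dimension their fixed point
  multiplicities grow at most exponentially with the word length.
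\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $\Diff(\C^n,0)$ be the group of germs of biholomorphisms fixing
the origin. Its subgroups arise as holonomy groups of foliations and
as stabilizers of points under analytic actions. One measure of the
complexity of a subgroup $G$ is the intersection multiplicity of
$g(V)$ and $W$, where $V,W$ are germs of varieties and $g\in G$. The
basic case, in which the graph of $g$ is intersected with the
diagonal, is the fixed point multiplicity
\begin{equation}
  \mu(g)=\dim_\C \C[[x]]/(g(x)-x).
\end{equation}

Following work of Shub and Sullivan \cite{ShubSull}, uniform bounds
for these numbers were obtained by Arnold \cite{Arnold} for cyclic
groups, by Seigal and Yakovenko \cite{SY} for finitely generated
abelian groups, and by Binyamini for Lie groups.

\begin{Thm}[\protect{\cite[Theorem 5]{Bin}}]\label{thm:bin}
  If a Lie group $G$ with finitely many components acts formally on
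  $(\C^n,0)$, then for any formal subschemes $V,W$ the intersection
  multiplicity of $g(V)$ and $W$ takes finitely many values as $g$
  ranges over $G$.
\end{Thm}

Rib\'on \cite{RibFin} identified the groups that embed in such Lie
groups as those with finite-dimensional Zariski closure. In
\cite{RibPlane} he characterized the groups that satisfy the
conclusion when $n=2$. The conclusion fails for every non-nilpotent
group of germs tangent to the identity (acting on the first factor of
$\C^n\times\C^n$), because $\mu$ is unbounded on iterated
commutators. Seigal and Yakovenko asked how the multiplicities grow in
non-solvable groups, and suggested that the answer is governed by the
distinction between solvable groups and groups with free subgroups.
For linear groups this distinction is exhaustive.

\begin{Thm}[\protect{\cite[Theorem 1]{Tits}}]\label{thm:tits}
  A subgroup of $\operatorname{GL}(n,\C)$ is either virtually solvable
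  or contains a non-abelian free group.
\end{Thm}

Whether the same holds in $\Diff(\C^n,0)$ is an open problem, stated
for instance by Cerveau and D\'eserti \cite[\S6]{CD}. Particular free
groups of germs are known \cite{BCL}, and the alternative holds for
polynomial automorphisms of the plane \cite{Lamy}. For general
non-solvable groups of germs the closest results that we know are
dynamical: the work of Nakai \cite{Nakai} on dense orbits in dimension
one, and the recurrence theorems of Rebelo and Reis \cite{RR} and of
Rib\'on \cite{RibRec}, which build on an argument of Ghys \cite{Ghys}.

By Theorem~\ref{thm:tits}, the problem concerns germs tangent to the
identity. The usual ping-pong argument does not apply to them. All the
maps fix the origin, so ping-pong must be played elsewhere. But the
domain of a long word may be disconnected, and a word that moves
points in one component could still be the identity in the component
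of the origin.

In this paper we prove the Tits alternative for all groups that
preserve none of a few explicit formal structures. The result covers
holomorphic germs in even dimension and real analytic germs in every
dimension $n\ge2$. In even dimension we also bound $\mu$ exponentially
on the free subgroups that we construct, although their generators
need not be algebraic. We do not settle the problem in full: dimension
one, non-real groups in odd dimension, and groups with an invariant
structure remain open. The statements and some consequences are
collected in~\secref{sec:statement}, and the two main steps are proved
in~\secref{sec:proofs}.

\section{Statement of our results}
\label{sec:statement}

\subsection{Notation}
\label{sec:notation}

Throughout the paper $n\ge2$. We write $\cO=\C[[x_1,\ldots,x_n]]$,
with maximal ideal $\fm$ and field of fractions $K$. Let $T\simeq\cO^n$
be the module of formal vector fields and let $T_K=K\otimes_\cO T$.
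The Lie derivative along $X$ is denoted by $L_X$. In $\cO$-modules the
word \emph{closed} refers to the $\fm$-adic topology. A series, map or
vector field is \emph{real} if its Taylor coefficients are real, and a
group is real if its elements are. The \emph{leading term} of a field
is its first non-zero homogeneous component. A statement about all
fields \emph{of high order} is a statement about all fields in
$\fm^NT$ for some $N$, and similarly for other tensors.

Let $G$ be a subgroup of the group $\Diff[[\C^n,0]]$ of formal
diffeomorphisms. It need not be finitely generated. We write $j^pg$
for the $p$-jet of $g$, and $G_p$ for the normal subgroup of elements
with $j^pg=\id$. Every $h\in G_1$ is the time-one map of a unique
formal field $\log h\in\fm^2T$ \cite[\S3]{IY}. For a subgroup
$H\subset G_1$, let $\Lie(H)$ be the smallest closed Lie subalgebra of
$T$ \emph{over $\R$} that contains $\log h$ for all $h\in H$. Its
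$k$-jets form the Lie algebra of the real Zariski closure of the
unipotent group $j^kH$. We always write $\fg=\Lie(G_1)$.

\subsection{The alternative}

We say that $G$ \emph{has an invariant structure} if at least one of
the following holds.
\begin{enumerate}
\item[(a)] $G$ preserves a formal subvariety of dimension strictly
  between $0$ and $n$, i.e.\ a radical ideal other than $0$, $\fm$ and
  $\cO$.
\item[(b)] A subgroup of finite index in $G$ preserves a formal
  distribution, i.e.\ a $K$-subspace of $T_K$ other than $0$ and
  $T_K$.
\item[(c)] $G$ normalizes a non-trivial finite subgroup of
  $\Diff[[\C^n,0]]$.
\item[(d)] $n\ge3$ and $G$ preserves a formal volume form up to
  constant factors.
\end{enumerate}
The following is our main result.

\begin{Thm}\label{thm:main}
  Let $G\subset\Diff(\C^n,0)$, and suppose that $n$ is even or that
  $G$ is real. Then $G$ is virtually solvable, or contains a
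  non-abelian free group, or has an invariant structure.
\end{Thm}

The cases (a)--(d) mark the limits of our proof. We know of no
counterexample to the Tits alternative among them.
Theorem~\ref{thm:main} is deduced below from a formal theorem and an
analytic one.

\subsection{Groups without invariant structures}

Cartan's classification concerns transitive Lie algebras of vector
fields, whereas every element of $\fg$ vanishes to second order at the
origin. Nevertheless, in the absence of invariant structures we have
the following.

\begin{Thm}\label{thm:structure}
  Suppose that $G\subset\Diff[[\C^n,0]]$ has no invariant structure
  and that $G_1$ is not nilpotent. Then, after a formal change of
  coordinates, $\fg$ contains all real divergence-free fields of high
  order. If $G$ is real, the change of coordinates can be chosen real.
\end{Thm}

This is proved in~\secref{sec:proof-structure}.

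\subsection{Free subgroups and growth of multiplicities}

Let $\fs$ be the Lie algebra of real formal fields that are
Hamiltonian for the standard symplectic form if $n$ is even, and
divergence-free if $n$ is odd. We call $G$ \emph{large} if, after a
formal change of coordinates, $\fg$ contains all elements of $\fs$ of
high order. For odd $n$ we also require $G$ and the change of
coordinates to be real.

\begin{Thm}\label{thm:free}
  Let $G\subset\Diff(\C^n,0)$ be large. For any $g_1,\ldots,g_r\in G$
  and $p\ge1$ there exist $h_1,\ldots,h_r\in G$ with $j^ph_i=j^pg_i$
  that freely generate a free group.

  If $n$ is even, they can be chosen so that for some constant $C$,
  every non-trivial reduced word $w$ in $h_1,\ldots,h_r$ of length
  $|w|$ satisfies
  \begin{equation}\label{eq:exp-bound}
    \mu(w)\le C^{|w|}.
  \end{equation}
\end{Thm}

The proof is given in~\secref{sec:proof-free}. The first assertion is
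an analog, for the topology of jets, of the theorem of Breuillard and
Gelander on dense free subgroups \cite{BG}. It also covers part of
case (d), since a group of symplectic or volume-preserving germs may be
large. If $r\ge2$ and the $g_i$ are tangent to the identity, then
$\mu$ is unbounded on the free group, and \eqref{eq:exp-bound} takes
the place of the uniform bound in Theorem~\ref{thm:bin}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Suppose that $G$ has neither a non-abelian free subgroup nor an
  invariant structure. Free subgroups lift from quotients, so $G/G_1$
  is virtually solvable by Theorem~\ref{thm:tits}. If $G_1$ were not
  nilpotent, then $G$ would be large by Theorem~\ref{thm:structure},
  contradicting Theorem~\ref{thm:free}. Hence $G_1$ is nilpotent and
  $G$ is virtually solvable.
\end{proof}

\begin{Ex}\label{ex:shears}
  Let $f,g\in\Diff(\C^2,0)$ be any two germs with
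  \begin{equation}
    j^2f=(x_1+x_2^2,\,x_2),\qquad j^2g=(x_1,\,x_2+x_1^2).
  \end{equation}
  Then $f^Ng^N$ and $f^{2N}g^{2N}$ generate a free group of rank two
  for all large $N$ (see Remark~\ref{rem:shears}). Thus a finite jet
  can force the existence of a free subgroup, even though every jet
  group of $\langle f,g\rangle$ is nilpotent.
\end{Ex}

\subsection{Two applications}

The Zariski closure of $G$ is the inverse limit of the complex Zariski
closures of the groups $j^kG$.

\begin{Cor}
  Let $G$ be as in Theorem~\ref{thm:main}. If for some $p$ the Zariski
  closure of $G$ contains every formal diffeomorphism with trivial
  $p$-jet, then $G$ contains a non-abelian free group.
\end{Cor}
\begin{proof}
  We may take $p\ge1$. The group $D$ of these diffeomorphisms has
  connected jet groups, so it lies in the closure of every subgroup of
  finite index in $G$. Solvability passes to the Zariski closure. So
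  do commutation with a given map and preservation of an ideal, a
  distribution or a line of volume forms, as one checks jet by jet.
  The group $D$, whose Lie algebra is $\fm^{p+1}T$, is not solvable
  and has no invariant structure. Now apply Theorem~\ref{thm:main}.
\end{proof}

In the plane the list of structures can be shortened.

\begin{Cor}
  A subgroup of $\Diff(\C^2,0)$ that is not virtually solvable
  contains a non-abelian free group, or preserves a formal curve, or
  normalizes a non-trivial finite group of formal diffeomorphisms.
\end{Cor}
\begin{proof}
  We must show that (b) implies (a) when $G$ has no non-abelian free
  subgroup. It suffices to find a curve with finite $G$-orbit. The
  distribution in (b) is a formal foliation. If it is non-singular,
  take the leaf through the origin. Otherwise consider the minimal
  reduction of singularities in which the non-invariant components of
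  the exceptional divisor are disjoint and everywhere transverse to
  the foliation.

  If no component is invariant, then there is only one component, and
  every direction is tangent to exactly one invariant branch. Some
  direction has a finite orbit, because $G/G_1$ is virtually solvable.

  Otherwise, Camacho's theorem \cite{Camacho} says that a connected
  invariant divisor with negative definite intersection form, whose
  dual graph is a tree, meets a separatrix not contained in it. Hence
  some singular point of the reduced foliation is not a corner. This
  assertion depends on a finite jet of the foliation, so it also holds
  in the formal case. Each of the finitely many such points carries
  exactly one formal separatrix transverse to the divisor. These
  separatrices are permuted by every symmetry of the foliation.
\end{proof}

\section{Proofs}
\label{sec:proofs}

It remains to prove Theorems~\ref{thm:free}
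and~\ref{thm:structure}. The two proofs are independent.

\subsection{Proof of Theorem~\ref{thm:free}}
\label{sec:proof-free}

For a germ $h$ and $\e>0$ put $h_\e(x)=\e^{-1}h(\e x)$. We first show
that rescaled elements of $G$ approximate polynomial shears. The
approximation of flows by elements of a non-solvable group is familiar
in dimension one \cite{Nakai}. We use the following theorem of Malcev
\cite[Theorem 2.1]{Rag}: a closed subgroup of a simply connected
nilpotent Lie group is cocompact if it lies in no proper connected
closed subgroup.

We call a homogeneous polynomial field $X$ a \emph{shear} if
$X(x+tX(x))=X(x)$ for all $t$. Its flow is then $x\mapsto x+tX(x)$.

\begin{Lem}\label{lem:flows}
  Let $H\subset\Diff(\C^n,0)$ be a group of germs tangent to the
  identity, and let the shear $X$ be the leading term of an element of
  $\Lie(H)$. Fix $t,R,\delta>0$. For every sufficiently small $\e>0$
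  there is $h\in H$ such that $h_\e$ and $h_\e^{-1}$ extend
  holomorphically to the ball $|x|<R$ and satisfy there
  \begin{equation}
    |h_\e^{\pm1}(x)-(x\pm tX(x))|<\delta.
  \end{equation}
\end{Lem}
\begin{proof}
  Let $d\ge2$ be the degree of $X$. The group
  $\mathcal N=\exp(j^d\Lie(H))$ contains the jet $\tau=x+X(x)$, and no
  proper connected closed subgroup of $\mathcal N$ contains $j^dH$.
  Apply Malcev's theorem to the closure of $j^dH$. We obtain a compact
  set $Q\ni\id$ such that the left $j^dH$-translates of its interior
  cover $\mathcal N$. Finitely many of them cover $Q\tau^{-1}$. Hence
  there is a finite set $S\subset H$ such that, starting from
  $\kappa_0=\id$, we can successively choose $s_k\in S$ with
  \begin{equation}
    \kappa_{k+1}:=(j^ds_k)\,\kappa_k\,\tau^{-1}\in Q.
  \end{equation}

  Regard each $\kappa_k$ as a polynomial map of degree at most $d$.
  Since $Q$ is compact and $S$ is finite, the germs
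  $f_k=\kappa_{k+1}^{-1}s_k\kappa_k$ and their inverses are
  holomorphic and uniformly bounded on a fixed ball. They satisfy
  $j^df_k=\tau$. Therefore
  \begin{equation}\label{eq:euler}
    (f_k^{\pm1})_\e(x)=x\pm\e^{d-1}X(x)+O(\e^d),\qquad
    (\kappa_k^{\pm1})_\e(x)=x+O(\e),
  \end{equation}
  uniformly in $k$ and on bounded sets. Put
  $m=\lfloor t\e^{1-d}\rfloor$ and
  \begin{equation}
    h=s_{m-1}\cdots s_0=\kappa_mf_{m-1}\cdots f_0.
  \end{equation}
  By \eqref{eq:euler}, the rescaled product of the $f_k$ is an Euler
  scheme for $X$ with step $\e^{d-1}$ and error $O(\e^d)$ per step. As
  $\e\to0$ it converges to the time-$t$ flow of $X$, uniformly on
  bounded sets. The same argument applies to the inverse, with $-X$ in
  place of $X$.
\end{proof}

\begin{Lem}\label{lem:deep}
  Let $G$ be large and $p\ge1$. After a linear change of coordinates,
  real if $n$ is odd, every non-zero homogeneous element of $\fs$ of
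  high order is the leading term of an element of $\Lie(G_p)$.
\end{Lem}
\begin{proof}
  The $p$-th term of the lower central series of $G_1$ lies in $G_p$.
  Passing to real Zariski closures in each jet group, we see that
  $\Lie(G_p)$ contains all brackets of length $p$ of elements of
  $\fg$.

  Let $\fs_a$ be the space of homogeneous elements of $\fs$ of degree
  $a+1$. It is an irreducible $\fs_0$-module. For $a,b\ge1$ the
  submodule $[\fs_a,\fs_b]$ of $\fs_{a+b}$ is non-zero: it contains
  $[x_i^{a+1}\partial_j,x_j^{b+1}\partial_i]$, where $i\ne j$ and
  $x_i,x_j$ are conjugate coordinates if $n$ is even. Thus
  $[\fs_a,\fs_b]=\fs_{a+b}$. In the coordinates that show $G$ to be
  large, $\Lie(G_p)$ therefore contains $\fs_a$ for all large $a$.
  Leading terms depend only on the linear part of the change of
  coordinates.
\end{proof}

The idea of the proof is to choose generators so that no periodic
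orbit of any word can reach the boundary of a fixed ball while staying
inside it. A relation would produce a family of periodic orbits
extending from the origin to the boundary. The mechanism is modeled on
the filtration that confines the periodic orbits of H\'enon maps
\cite{FM} and on its use for ping-pong in \cite{Lamy}. Our version
involves only a bounded region, and so it survives perturbation.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
  We use the coordinates of Lemma~\ref{lem:deep} and fix a large even
  integer $d$. Put $\F=\C$ if $n$ is even and $\F=\R$ if $n$ is odd.
  Let $B$ be the closed unit ball of $\F^n$.

  \emph{The shears.} For even $n$, let $\Lambda\subset\C^n$ be a
  Lagrangian subspace cut out by real linear forms
  $\ell_1,\ldots,\ell_{n/2}$, and let $X_\Lambda$ be the Hamiltonian
  field of $\sum\ell_j^{d+1}$. For odd $n$, let $\Lambda=\R v$ be a
  line and let $X_\Lambda=\operatorname{dist}(x,\Lambda)^d\,v$. In both
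  cases $X_\Lambda\in\fs$ is a shear of degree $d$ whose zero set in
  $\F^n$ is $\Lambda$.

  Let $A_i$ be the linear part of $g_i$. Choose $2r$ such subspaces
  $\Lambda_i,\Lambda_i'$, for $1\le i\le r$, so that any two of them
  meet only at $0$ and $A_i\Lambda_i\cap\Lambda_i'=0$. For lines this
  is clearly possible. For Lagrangians, note that the symplectic group
  is transitive on $\mathbb P^{n-1}$. By a dimension count, a generic
  complex Lagrangian is therefore transverse to any given subspace of
  dimension $n/2$. So our conditions define a non-empty Zariski open
  set, and real Lagrangians are Zariski dense.

  For $t>0$ consider the polynomial automorphisms
  \begin{equation}
    U_i(x)=A_i(x+tX_{\Lambda_i}(x)),\qquad
    V_i(x)=x+tX_{\Lambda_i'}(x).
  \end{equation}
  We call $U_i^{\pm1},V_i^{\pm1}$ the \emph{model letters}. To each
  model letter $F$ we attach a pair $(\Lambda_F^-,\Lambda_F^+)$. The
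  pair is $(\Lambda_i,A_i\Lambda_i)$ for $U_i$ and
  $(\Lambda_i',\Lambda_i')$ for $V_i$, and it is reversed for the
  inverses.

  Choose $0<\eta<1$ so that a point within $2\eta$ of both subspaces
  in any of the transverse pairs above has norm less than $1/2$. If
  $x$ and $x+tX_\Lambda(x)$ lie in a fixed ball, then $X_\Lambda$ is
  $O(1/t)$ at both points, so both are close to $\Lambda$. We can
  therefore fix $t$ so large that for every model letter $F$,
  \begin{equation}\label{eq:squeeze}
    x,F(x)\in2B\ \Longrightarrow\
    \operatorname{dist}(x,\Lambda_F^-)<\eta,\quad
    \operatorname{dist}(F(x),\Lambda_F^+)<\eta.
  \end{equation}

  \emph{The generators.} By Lemmas~\ref{lem:flows}
  and~\ref{lem:deep}, for small $\e$ there are $s_i,s_i'\in G_p$ whose
  rescalings approximate the time-$t$ flows of
  $X_{\Lambda_i},X_{\Lambda_i'}$ on a large ball. Also
  $(g_i^{\pm1})_\e\to A_i^{\pm1}$. We may thus arrange that the maps
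  $(g_is_i)_\e^{\pm1}$ and $(s_i')_\e^{\pm1}$ are analytic near $B$
  and differ on $B$ from $U_i^{\pm1}$ and $V_i^{\pm1}$ by less than
  $\eta$. Set $h_i=s_i'g_is_i$. Then $j^ph_i=j^pg_i$.

  Let $w$ be a non-trivial reduced word in the $h_i$. Conjugation
  affects neither the triviality of $w$ nor $\mu(w)$, so we may assume
  that $w$ is cyclically reduced. Write $w_\e=f_{m-1}\cdots f_0$ with
  $m=2|w|$, where each $f_k$ is one of the maps just described. Let
  $F_k$ be the corresponding model letter.

  We claim that $\Lambda_{F_k}^+\cap\Lambda_{F_{k+1}}^-=0$ for all
  $k\in\Z/m$. Inside a factor $h_i^{\pm1}$ these two subspaces are
  $A_i\Lambda_i$ and $\Lambda_i'$. Between two factors with exponents
  of the same sign they are $\Lambda_i'$ and $\Lambda_j$. Between
  factors with opposite signs they are $\Lambda_i,\Lambda_j$ or
  $\Lambda_i',\Lambda_j'$, and then $i\ne j$. This proves the claim.
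  Now \eqref{eq:squeeze} and the choice of $\eta$ show that for every
  sequence $(x_k)_{k\in\Z/m}$ in $B$,
  \begin{equation}\label{eq:isolation}
    |x_{k+1}-F_k(x_k)|\le\eta\ \text{ for all }k
    \quad\Longrightarrow\quad |x_k|<1/2\ \text{ for all }k.
  \end{equation}

  \emph{Freeness.} Let $\Omega$ be the open set of points $x_0$ for
  which $x_0$ and all the successive images $x_{k+1}=f_k(x_k)$,
  $0\le k<m$, lie in the interior of $B$. Let $\Omega_0$ be its
  component containing the origin. Suppose that $w=\id$ as a germ. By
  analytic continuation $x_m=x_0$ throughout $\Omega_0$, so there
  $|x_k|<1/2$ for all $k$ by \eqref{eq:isolation}. By continuity the
  closure of $\Omega_0$ lies in $\Omega$. Thus $\Omega_0$ is a
  non-empty bounded subset of $\F^n$ that is both open and closed,
  which is impossible.

  \emph{Multiplicities.} Let $n$ be even. Eliminating
  $x_1,\ldots,x_{m-1}$ shows that $\mu(w)$ is the multiplicity at the
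  origin of the map
  \begin{equation}
    \Psi:B^m\to\C^{nm},\qquad
    \Psi(x_0,\ldots,x_{m-1})=(x_{k+1}-f_k(x_k))_{k\in\Z/m}.
  \end{equation}
  Deform each $f_k$ linearly to $F_k$. By \eqref{eq:isolation}, no
  zero meets the boundary of $B^m$ during the deformation. The zero
  sets are therefore compact analytic sets, hence finite, and the
  number of zeros counted with multiplicity is constant. The final
  system consists of $nm$ polynomials of degree at most $d$. By
  B\'ezout's theorem, $\mu(w)\le d^{nm}=d^{2n|w|}$.
\end{proof}

\begin{Rem}\label{rem:shears}
  In Example~\ref{ex:shears}, a non-trivial reduced word is conjugate
  to a cyclically alternating product of letters $f^{aN}$ and $g^{aN}$
  with $a\in\{\pm1,\pm2\}$. With $\e=t/N$ and $N\to\infty$, the
  rescaled letters converge to the time-$at$ flows of
  $x_2^2\partial_1$ and $x_1^2\partial_2$. These shears vanish on
  transverse lines. So \eqref{eq:isolation} holds for large $t$, and
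  the argument above applies.
\end{Rem}

\subsection{Proof of Theorem~\ref{thm:structure}}
\label{sec:proof-structure}

We first determine $\fg$ at the generic point. We then construct a
ring of functions from $\fg$ and use it to return to the origin. Two
known results are needed. The first is Cartan's classification.

\begin{Thm}[Cartan, see \cite{SS}]\label{thm:cartan}
  Let $\fl$ be an infinite-dimensional graded Lie algebra of
  polynomial vector fields over an algebraically closed field of
  characteristic zero. Suppose that $\fl$ contains the constant fields
  and that its linear fields act irreducibly on them. Then $\fl$ is
  the algebra of all fields, of all divergence-free fields, or of all
  Hamiltonian fields for a constant symplectic form, in the last two
  cases possibly extended by the Euler field.
\end{Thm}

We call a multilinear non-commutative polynomial
\emph{$e$-alternating} if all its variables are partitioned into sets
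of size $e$ and it is alternating in each set.

\begin{Thm}[\protect{\cite[Theorem 12.1]{Raz}}]\label{thm:raz}
  For a complex simple Lie algebra of dimension $e$ there is an
  $e$-alternating polynomial of positive degree that takes a non-zero
  scalar value on suitable operators of the adjoint representation.
\end{Thm}

From now on $G$ satisfies the hypotheses of
Theorem~\ref{thm:structure}. We begin with three observations.

First, since (a) fails, every non-zero $G$-invariant ideal of $\cO$
contains a power of $\fm$.

Second, $G$ normalizes $\fg$. Since (b) fails, $K\fg=T_K$. The
annihilator of $T/\cO\fg$ is then a non-zero invariant ideal, so
\begin{equation}\label{eq:transitive}
  \cO\fg\supset\fm^NT\quad\text{for some }N.
\end{equation}

Third, a closed $G$-invariant $\R$-subspace of formal tensor fields is
$\fg$-invariant. Indeed, for $g\in G_1$ the operator $L_{\log g}$ is
the $\fm$-adically convergent logarithm of $g^*$. The same holds for a
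$G$-invariant $K$-subspace of tensors with coefficients in $K$,
because its elements with coefficients in $\cO$ form a closed
submodule that spans it.

\begin{Lem}\label{lem:split}
  Let $E$ be a finite commutative $\cO$-algebra with an action of $G$
  compatible with the action on $\cO$. If $K\otimes_\cO E$ is reduced,
  then it is a product of copies of $K$.
\end{Lem}
\begin{proof}
  Let $U=\spec\cO\setminus\{\fm\}$. The Fitting ideals of a finitely
  generated $\cO$-module with a compatible $G$-action are invariant.
  Each of them is zero or contains a power of $\fm$, so the module is
  locally free on $U$. This applies to $E$ and to the module of
  differentials $\Omega_{E/\cO}$. The latter is a torsion module,
  since $K\otimes E$ is reduced, and so it vanishes on $U$. Hence $E$
  defines a finite \'etale cover of $U$. By the purity theorem
  \cite[Expos\'e X, 3.4]{SGA2}, $U$ is simply connected when $n\ge2$.
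  The cover is therefore trivial.
\end{proof}

Let $y=(y_1,\ldots,y_n)$ be new variables, and let $\mathcal W$ be the
Lie algebra of formal vector fields in $y$ with coefficients in $K$.
Taylor expansion $X\mapsto\widetilde X=X(x+y)$ is a homomorphism of
Lie algebras $T\to\mathcal W$. Let $\cL\subset\mathcal W$ be the
$y$-adic closure of the $K$-span of $\widetilde\fg$. Let
$\fl=\bigoplus_{k\ge-1}\fl_k$ be the graded algebra of its leading
terms, where $\fl_k$ has degree $k+1$ in $y$. Thus $\fl_{-1}=T_K$ and
$\fl_0\subset\End(T_K)$.

This construction is independent of coordinates. A formal
diffeomorphism $g$ acts semilinearly on $\mathcal W$, by the
substitution $x\mapsto g(x)$ together with the change of variable
$y\mapsto g(x+y)-g(x)$, and this action takes $\widetilde X$ to
$\widetilde{g^*X}$. In particular $\cL$ and $\fl_0$ are $G$-invariant.

If $\sum c_iX_i=0$ with $c_i\in K$ and $X_i\in\fg$, then
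$\sum c_iL_{X_i}$ acts on tensors through the linear part of
$\sum c_i\widetilde X_i$. All elements of $\fl_0$ arise in this way.
Consequently every $G$-invariant $K$-subspace of tensors is an
$\fl_0$-submodule.

\begin{Prop}\label{prop:generic}
  One of the following holds.
  \begin{enumerate}
  \item[(W)] $\cL=\mathcal W$.
  \item[(S)] $n=2$, the fields in $\fg$ preserve a formal area form
    $\omega$, and in coordinates with $\omega=dx_1\wedge dx_2$ the
    algebra $\cL$ consists of all divergence-free elements of
    $\mathcal W$.
  \end{enumerate}
\end{Prop}
\begin{proof}
  If fields $X_i$ are linearly independent over $\C$, then the
  $\widetilde X_i$ are independent over $K$. To see this, take a
  shortest relation $\sum c_i\widetilde X_i=0$ with one coefficient
  equal to $1$. Applying $\partial_{x_j}-\partial_{y_j}$ shows that all
  the $c_i$ are constant. So if $\cL$ were finite-dimensional, $\fg$
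  would be finite-dimensional too. Then $G_p$ would be trivial for
  some $p$, and $G_1$ would be nilpotent. Hence $\fl$ is
  infinite-dimensional.

  Next we show that $\fl_0$ is absolutely irreducible. Let
  $\mathcal A\subset\End(T_K)$ be the unital associative algebra that
  it generates. The subspace $\operatorname{rad}(\mathcal A)T_K$ is
  proper and $G$-invariant, hence zero, so $\mathcal A$ is semisimple.
  Let $Z$ be its center. Lemma~\ref{lem:split}, applied to
  $Z\cap\End(T)$, shows that $Z$ is a product of copies of $K$. The
  group $G$ permutes the primitive idempotents of $Z$, so the failure
  of (b) gives $Z=K$. Over $\overline K$ the $\fl_0$-module $T_K$ is
  therefore a sum $V_1\oplus\cdots\oplus V_s$ of isomorphic irreducible
  modules, each of them faithful.

  Suppose that $s\ge2$, and let $Y\in\fl_1$. For $u\in V_i$ and
  $v\in V_j$ with $i\ne j$, the element $[[Y,u],v]=[[Y,v],u]$ lies in
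  $V_i\cap V_j=0$. By faithfulness $[Y,u]=0$ for all such $u$, so
  $Y=0$. Then $\fl_k=0$ for all $k\ge1$, a contradiction. Hence $s=1$,
  and Theorem~\ref{thm:cartan} applies over $\overline K$.

  Suppose that (W) fails. Then $\fl_0$ is reductive and $\fl_1$ is
  divergence-free. Consider the connections on the canonical bundle
  given by $\nabla\nu=-\alpha\otimes\nu$, where
  $\nu=dx_1\wedge\cdots\wedge dx_n$ and $\alpha\in T_K^*$. They form an
  affine space, which Taylor expansion identifies $G$-equivariantly
  with the space of values at $y=0$ of such connections in the
  variable $y$. A field $Y\in\cL$ vanishing at $y=0$ acts on this
  space by the affine vector field
  \begin{equation}
    \alpha\longmapsto(L_Y\alpha+d\dv Y)\big|_{y=0}.
  \end{equation}
  Since $\fl_1$ is divergence-free, the action factors through
  $\fl_0$. Its linear part is irreducible and non-trivial, so
  $H^0(\fl_0,T_K^*)=H^1(\fl_0,T_K^*)=0$. There is thus a unique fixed
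  point $\alpha$. By uniqueness the corresponding connection is
  $G$-invariant. Its poles would form an invariant hypersurface, so it
  has none.

  If $d\alpha=0$, write $\alpha=d\phi$. Then $G$ preserves
  $\omega=e^\phi\nu$ up to constants. Otherwise $d\alpha$ is a non-zero
  invariant $2$-form, and its kernel is zero because (b) fails. Then
  $\omega=(d\alpha)^{n/2}$ is invariant, and it is a volume form
  because its zeros would form an invariant hypersurface. Since (d)
  fails, in both cases $n=2$. The group $G_1$ preserves $\omega$
  exactly. In coordinates with $\omega=dx_1\wedge dx_2$ all elements of
  $\cL$ are therefore divergence-free, and Theorem~\ref{thm:cartan}
  gives (S).
\end{proof}

In case (W) put $M=T$ and $F=\fg$. In case (S) put $M=\Sym^2T$, and
let $F\subset M$ be the closed $\R$-span of the squares $X^2$ with
$X\in\fg$. In both cases $F$ is closed and $G$-invariant. By
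\eqref{eq:transitive}, $\cO F$ contains all elements of $M$ of high
order.

The next lemma produces multiplication by a function from Lie
derivatives alone. In case (W) the idea is Razmyslov's \cite{Raz}, who
used alternating polynomials to recover the ring of functions from the
algebra of all vector fields. In case (S) these polynomials act on $T$
by zero, which is why we pass to $\Sym^2T$.

\begin{Lem}\label{lem:multiplier}
  There is a non-zero $f\in\fm$ with $fF\subset F$.
\end{Lem}
\begin{proof}
  Give a homogeneous field of degree $k+1$ the weight $k$. Put
  $e=n^2+2n$ in case (W) and $e=7$ in case (S). The fields of weights
  $-1$ and $0$ in $\cL$ form spaces of dimensions $n$ and $e-2n$.
  Hence any $e$ linearly independent homogeneous elements of $\cL$
  have total weight at least $0$.

  Let $\Phi$ be an $e$-alternating polynomial, let $Y_i\in\cL$, and
  let $\sigma$ be a tensor field in $y$. If the $Y_i$ and $\sigma$ are
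  homogeneous, then $\Phi(L_{Y_1},L_{Y_2},\ldots)\sigma$ is zero or
  has degree at least that of $\sigma$. By multilinearity we obtain in
  general
  \begin{equation}\label{eq:order-zero}
    \bigl(\Phi(L_{Y_1},L_{Y_2},\ldots)\sigma\bigr)(0)
    =\Phi_0(Y_1,Y_2,\ldots)\,\sigma(0).
  \end{equation}
  Here $\Phi_0$ is an endomorphism of the fiber that depends
  $K$-multilinearly on finite jets of the $Y_i$. We claim that there
  is a real $\Phi$ of positive degree for which $\Phi_0$ does not
  vanish identically on $M_K=K\otimes M$.

  \emph{Case} (W). The projective vector fields form a copy of
  $\fsl_{n+1}$ in $\cL$. It has dimension $e$ and contains the
  constant fields. The polynomial of Theorem~\ref{thm:raz} therefore
  has $\Phi_0\ne0$, and so does its real or its imaginary part.

  \emph{Case} (S). Let $\Phi$ be the standard polynomial of degree
  seven, and let $Y_1,\ldots,Y_7$ be the fields with Hamiltonians
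  \begin{equation}
    y_1,\quad y_2,\quad y_1^2,\quad y_1y_2,\quad y_2^2,\quad
    y_1^2y_2,\quad y_1y_2^2.
  \end{equation}
  In the enveloping algebra of the polynomial Hamiltonian fields,
  $\Phi(Y_1,\ldots,Y_7)$ equals
  \begin{equation}\label{eq:s7}
    u=\frac18\sum_{\pi\in S_7}\sgn(\pi)\,Y_{\pi(1)}
    [Y_{\pi(2)},Y_{\pi(3)}][Y_{\pi(4)},Y_{\pi(5)}]
    [Y_{\pi(6)},Y_{\pi(7)}].
  \end{equation}
  Expand $u$ in a Poincar\'e--Birkhoff--Witt basis with positive
  weights on the left and negative weights on the right. Let
  $u_0\in U(\fsl_2)$ be the sum of the terms all of whose factors have
  weight zero. Taking $\sigma$ constant in \eqref{eq:order-zero}, we
  see that $\Phi_0(Y_1,\ldots,Y_7)$ is the action of $u_0$.

  The element $u$ kills the constant function. By
  \eqref{eq:order-zero} and its translates, it kills all polynomial
  functions, and hence also their Hamiltonian fields. So $u_0$ acts by
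  zero on $\Sym^0\C^2$ and on $\Sym^1\C^2$.

  By \eqref{eq:s7}, $u_0$ has degree at most four. We compute its
  symbol of degree four at $\xi\in\fsl_2^*$, extended by zero to the
  other weights. Let $a,b,c$ be the values of $\xi$ on
  $y_1^2,y_1y_2,y_2^2$, and let $\Delta=b^2-ac$ be the invariant
  quadratic form. Put $\beta=\xi([\cdot,\cdot])$. Up to a non-zero
  constant, the symbol is $(\xi\wedge\beta^3)(Y_1,\ldots,Y_7)$. Since
  $\beta$ pairs only opposite weights, this factors as a non-zero
  constant times
  \begin{equation}
    (\xi\wedge\beta)(Y_3,Y_4,Y_5)\cdot
    \det\begin{pmatrix}a&2b\\2b&c\end{pmatrix}.
  \end{equation}
  The first factor is $\pm4\Delta$ and the second is
  $-(\Delta+3b^2)$. The $\fsl_2$-invariant component of $b^2$ is
  $\Delta/3$. The invariant component of the symbol is therefore a
  non-zero multiple of $\Delta^2$.

  It follows that the central component of $u_0$ is a polynomial of
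  degree exactly two in the Casimir element. Its value on an
  irreducible module is the normalized trace of $u_0$. The Casimir
  element takes distinct values on $\Sym^k\C^2$ for $k=0,1,2$, and the
  polynomial vanishes at the first two of them. So it does not vanish
  at the third. This proves the claim.

  Consider now the $G$-invariant $\R$-algebra
  \begin{equation}
    \cR=\{C\in\fm\End_\cO(M):\ CF\subset F\}.
  \end{equation}
  For $X_i\in\fg$, the operator $\Phi(L_{X_1},L_{X_2},\ldots)$
  preserves $F$ and maps $M$ into $\fm M$. By \eqref{eq:order-zero} it
  is multiplication by the matrix
  $\Phi_0(\widetilde X_1,\widetilde X_2,\ldots)$, so it belongs to
  $\cR$. The $K$-span of $\widetilde\fg$ is dense in $\cL$, and thus
  the claim gives $\cR\ne0$.

  The subalgebra $K\cR\subset\End(M_K)$ is $G$-invariant, hence an
  $\fl_0$-submodule. In case (W), $\End(M_K)$ is the sum of the scalars
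  and $\fsl_n$. In case (S) it is the sum of the scalars, the
  skew-symmetric matrices and the traceless symmetric matrices, with
  respect to the invariant quadratic form on $M_K$. These summands are
  irreducible and pairwise non-isomorphic, and each non-scalar one
  generates $\End(M_K)$ as an algebra. So $K\cR$ is either $K$ or
  $\End(M_K)$. In the first case any non-zero element of $\cR$ will
  do. In the second case we use a multilinear polynomial with rational
  coefficients whose values on $\End(M_K)$ are scalar and not all zero
  \cite{Formanek}. By multilinearity it takes a non-zero value on
  elements of $\cR$, and this value is the required $f$.
\end{proof}

The last step is a formal analog of the Stone--Weierstrass theorem.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
  Let
  \begin{equation}
    A=\R+\{f\in\fm:\ fF\subset F\}.
  \end{equation}
  This is a closed $G$-invariant $\R$-subalgebra of $\cO$, so it is
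  also $\fg$-invariant. By Lemma~\ref{lem:multiplier} the invariant
  ideal $(A\cap\fm)\cO$ is non-zero, and hence contains a power of
  $\fm$. Choose generators $f_1,\ldots,f_s\in A\cap\fm$ of this ideal.
  Then $\cO$ is a finite module over $\R[[f_1,\ldots,f_s]]\subset A$.

  Let $K_0$ be the field of fractions of $A$. Lemma~\ref{lem:split},
  applied to $\cO\otimes_A\cO$, shows that $K\otimes_{K_0}K$ is a
  product of copies of $K$. In other words $K/K_0$ is a finite Galois
  extension. Its Galois group $\Gamma$ preserves $\cO$, which is the
  integral closure of $A$ in $K$, and $\Gamma$ is normalized by $G$.
  Moreover $\Gamma$ fixes every $X\in\fg$: for $\gamma\in\Gamma$ the
  derivations $X$ and $\gamma X\gamma^{-1}$ agree on $K_0$, and hence
  on $K$. In particular $\Gamma$ fixes $F$ pointwise.

  The $\C$-linear elements of $\Gamma$ form a finite group of formal
  diffeomorphisms normalized by $G$. It is trivial because (c) fails.
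  So $\Gamma$ is either trivial or generated by an antilinear
  involution. In the second case the fixed elements of $\fm$ span
  $\fm$ over $\C$. We choose coordinates among them, and the
  involution becomes complex conjugation of coefficients. If $G$ is
  real, then $F$ and $A$ are real. Complex conjugation then already
  belongs to $\Gamma$, so our coordinates are real.

  Thus $A'=\cO^\Gamma$ is $\C[[x]]$ or $\R[[x]]$. It is a finite
  $A$-module with field of fractions $K_0$, so the conductor
  \begin{equation}
    \fc=\{f\in A':\ fA'\subset A\}
  \end{equation}
  is a non-zero $G$-invariant ideal of $A'$. Hence $\fc\cO$ contains a
  power of $\fm$. The $A'$-module $\fc F$ is contained in $F$, and its
  $\cO$-span contains all elements of $M$ of high order. Averaging
  over $\Gamma$, we conclude that
  \begin{equation}\label{eq:deep}
    F\supset(\fm^NM)^\Gamma\quad\text{for some }N.
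  \end{equation}
  In case (W) this says that $\fg$ contains all real fields of high
  order, and the proof is complete.

  In case (S), any two $\fg$-invariant area forms differ by a constant
  factor, by \eqref{eq:transitive}. After multiplying $\omega$ by a
  constant we may therefore assume that it is fixed by $\Gamma$. By
  integrating its coefficient in one variable, we may also choose the
  $\Gamma$-fixed coordinates so that $\omega=dx_1\wedge dx_2$. Let
  $P\subset A'\cap\fm$ be the closed $\R$-subspace of Hamiltonians of
  elements of $\fg$. For $X\in\fg$, $h\in P$ and $\sigma=X^2$ we have
  \begin{equation}
    \dv(\sigma\,dh)=X(Xh)\in P,
  \end{equation}
  where $\sigma\,dh$ denotes contraction. By linearity and continuity,
  $\dv(\sigma\,dh)\in P$ for every $\sigma\in F$.

  By \eqref{eq:transitive}, the $A'$-span of the forms $dh$ with
  $h\in P$ contains all $\Gamma$-fixed $1$-forms of high order.
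  Together with \eqref{eq:deep}, this shows that the sums of fields
  $\sigma\,dh$ include all $\Gamma$-fixed fields of high order. Every
  real function of high order is the divergence of such a field, and
  so belongs to $P$. Hence $\fg$ contains all real divergence-free
  fields of high order.
\end{proof}

\end{document}
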